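\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tV}{\widetilde{V}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\disc}{disc}
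\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

\title[Conductor-discriminant inequality up to degree twelve]{The conductor-discriminant inequality for normal models holds up to degree twelve and no further}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Deligne's discriminant to all normal models of a curve over a discretely valued field. For a hyperelliptic equation or a complete intersection, it is the valuation of the classical discriminant. We prove that if the model is a cover of degree at most $12$ of a regular arithmetic surface, such as the projective line, then its discriminant is at least the negative of the Artin conductor of the minimal regular model. The residue characteristic is arbitrary, the cover may be wildly ramified and non-Galois, and the model need not be Gorenstein. In every degree $n\geq 13$ the inequality is false. The proof rests on a new inequality for normal surface singularities. For a Gorenstein singularity of degree $n$ over a regular local ring it reads $-K^2\leq \max(n,8)\,p_g$.
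\end{abstract}

\maketitle

\section{Introduction}
This paper determines the degrees in which the Artin conductor of a cover of curves is always bounded by its discriminant.

\subsection{Main theorem}\label{Smain}
Let $K$ be a complete discretely valued field, with valuation $\nu_K$, valuation ring $\OO_K$, uniformizer $\pi$, and algebraically closed residue field $k$ of any characteristic. (A field with perfect residue field can be replaced by the completion of its maximal unramified extension without changing the conductors and discriminants below.) Fix a smooth, projective, geometrically integral $K$-curve $X$ of genus $g\geq 1$. A \emph{model} of $X$ is a flat projective $\OO_K$-scheme with generic fiber $X$.

A regular model $\mc{X}$ has an Artin conductor $\Art(\mc{X})=\chi(X_{\overline K})-\chi(\mc{X}_k)-\mathrm{Sw}$. Here $\chi$ is the $\ell$-adic Euler characteristic and $\mathrm{Sw}$ is the Swan conductor of $H^1(X_{\overline K},\mathbb{Q}_\ell)$. If $\mc{X}_k$ has $m$ irreducible components and $\varphi$ is the conductor exponent of the Jacobian of $X$, then by \cite[Proposition 1]{Liu94},
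\begin{equation}\label{Eliu}
-\Art(\mc{X})=m-1+\varphi.
\end{equation}
We write $\Art(X/K)$ for the Artin conductor of the minimal regular model. One wants to bound this number using a model that is easy to write down, such as the normalization of $\P^1_{\OO_K}$ along a map $X\to\P^1_K$. For maps of degree greater than $2$ that model need not be Gorenstein, so we must first say what its discriminant is.

Let $\lambda(\mc{F})=\det R\Gamma(\mc{F})$ denote the determinant of cohomology. Mumford \cite[Theorem 5.10]{Mum} and Deligne \cite{Del} constructed an isomorphism
\[
\mu\colon \lambda(\omega_X^{\otimes 2})\longrightarrow \lambda(\omega_X)^{\otimes 13},
\]
which exists for every family of smooth curves and commutes with base change. Let $\mc{W}$ be a Cohen--Macaulay model of $X$, for instance a normal one. Let $\omega_{\mc{W}}$ be its dualizing sheaf, and let $\omega_{\mc{W}}^{(2)}$ be $\omega_{\mc{W}}\otimes\omega_{\mc{W}}$ modulo torsion. We define the \emph{discriminant} $\Delta(\mc{W})\in\Z$ by the equality of lattices
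\[
\mu\bigl(\lambda(\omega_{\mc{W}}^{(2)})\bigr)=\pi^{\Delta(\mc{W})}\,\lambda(\omega_{\mc{W}})^{\otimes 13}.
\]
For Gorenstein $\mc{W}$ this is Deligne's discriminant. For a hyperelliptic equation or a complete intersection it is the valuation of the usual polynomial discriminant (Lemma~\ref{Lclassical}). For a normal cover of $\P^1_{\OO_K}$ it is given by vector bundles built from the multiplication table of the cover, with no resolution of singularities (Remark~\ref{Rbundles}).

\begin{theorem}\label{Tmain}
Let $X\to Y$ be a finite morphism of degree $n$ to a smooth projective $K$-curve. Let $\mc{Y}$ be a regular model of $Y$, and let $\mc{W}$ be the normalization of $\mc{Y}$ in $K(X)$.
\begin{enumerate}[\upshape (a)]
\item If $n\leq 12$, then
\begin{equation}\label{Emain}
-\Art(X/K)\leq \Delta(\mc{W}).
\end{equation}
\item If $n\leq 11$, then \eqref{Emain} is an equality if and only if $\mc{W}$ has only rational singularities and its minimal resolution is the minimal regular model of $X$.
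\item For every $K$ and every $n\geq 13$, there is such a morphism with $\mc{Y}=\P^1_{\OO_K}$ for which $-\Art(X/K)=n$ and $\Delta(\mc{W})=12$.
\end{enumerate}
\end{theorem}

By \eqref{Eliu}, part (a) bounds both the conductor exponent and the number of components for every curve of gonality at most $12$. The case $n=2$ already removes the hypothesis on the residue characteristic from the theorem of Obus and Srinivasan \cite{OS}.

\begin{corollary}\label{Chyp}
Suppose that $X$ is hyperelliptic over $\P^1_K$, and let $\Delta_{X/K}$ be the least valuation of the discriminant of an integral equation $y^2+h(x)y=f(x)$ for $X$. Then $-\Art(X/K)\leq\Delta_{X/K}$. Equality holds if and only if the model $\mc{W}$ defined by a minimal equation has at worst rational double points.
\end{corollary}

\begin{proof}
The normalization of $\mc{W}$ is again given by an integral equation, in a variable $y'$ with $y-\pi^m y'\in\OO_K[x]$ for some $m\geq 0$. This substitution divides the discriminant by $\pi^{4(2g+1)m}$ (see \cite{Liu96}). So $m=0$ and $\mc{W}$ is normal. Now apply Lemma~\ref{Lclassical} and Theorem~\ref{Tmain}. As $\mc{W}$ is Gorenstein, its rational singularities are rational double points. If it has no others, the dualizing sheaf of the minimal resolution is the pullback of $\OO_{\P^1}(g-1)$. That sheaf is nef, so the resolution is the minimal regular model.
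\end{proof}

Theorem~\ref{Tmain} comes from a statement about singularities, which appears to be new even over $\C$.

\begin{defn}\label{Dq}
Let $R$ be a complete normal local domain of dimension $2$ with residue field $k$. Let $U$ be its punctured spectrum and $V\to\Spec R$ its minimal resolution. The geometric genus $p_g(R)$ is the length of $H^1(V,\OO_V)$. Put $\Omega=H^0(U,\omega_U^{\otimes 2})$, let $\omega_R^{(2)}\subseteq\Omega$ be the image of $\omega_R\otimes\omega_R$, and set
\[
q(R)=\length\bigl(\Omega/H^0(V,\omega_V^{\otimes 2})\bigr)-\length\bigl(\Omega/\omega_R^{(2)}\bigr).
\]
If $R$ is Gorenstein, $K_V$ denotes the canonical divisor of $V$ supported on the exceptional curves.
\end{defn}

\begin{theorem}\label{Tlocal}
Suppose that $R$ is finite of degree $n$ over a regular local subring $S$. Then
\begin{equation}\label{Elocal}
q(R)\leq\bigl(\max(n,10)+1\bigr)\,p_g(R).
\end{equation}
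If $R$ is Gorenstein, then moreover $-K_V^2\leq\max(n,8)\,p_g(R)$.
\end{theorem}

The two inequalities are sharp for all $n\geq 10$ and all $n\geq 8$ respectively, by Example~\ref{Esharp}.

\begin{remark}
The proof of Theorem~\ref{Tmain}(a) uses only the local degrees at the singular points of $\mc{W}$, so the total degree may be arbitrary as long as these are at most $12$. If $R$ contains a field, one can take $S=k[[x,y]]$ for a minimal reduction $(x,y)$ of the maximal ideal, and then $n$ is the multiplicity of $R$. In equal characteristic, \eqref{Emain} therefore holds for every normal model whose points have multiplicity at most $12$.
\end{remark}

For canonical curves of degree at most $12$, normality can be dropped.

\begin{prop}\label{Pcanonical}
Let $2\leq g\leq 7$. Let $\mc{W}$ be a Gorenstein model of $X$ such that $H^0(\mc{W}_k,\OO)=k$ and $\omega_{\mc{W}}$ is globally generated. Then $-\Art(X/K)\leq\Delta(\mc{W})$.
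\end{prop}

This applies to a plane quartic, to the intersection of a quadric and a cubic in $\P^3$, and to the intersection of three quadrics in $\P^4$, whenever the equations are integral and their reductions cut out a curve.

\subsection{Related work of other authors}
\subsubsection{Conductors and discriminants}
Saito \cite[Theorem 1]{Saito} proved that
\begin{equation}\label{Esaito}
\Delta(\mc{X})=-\Art(\mc{X})\qquad\text{for every regular model }\mc{X},
\end{equation}
and deduced Ogg's formula for elliptic curves. The inequality in genus $2$ is due to Liu \cite{Liu94}. For hyperelliptic curves of any genus in residue characteristic different from $2$, it was proved by Srinivasan \cite{Sri15,Sri19} under conditions on the Weierstrass points, and then by Obus and Srinivasan \cite{OS} in general. Obus, Srinivasan and Stewart \cite{OSS,Stewart} recently treated cyclic covers $y^n=f(x)$ with $n$ invertible in $k$. Their bound holds for all such $n$ and uses a different invariant, namely $n-1$ times the discriminant of the reduced branch divisor. These arguments for cyclic covers compute the Swan conductor from the branch points and rely on the cover being tame. For plane curves, the comparison of conductor and discriminant is a question of Sutherland recorded in \cite{BKSW}. See \cite[Proposition 5.2]{BS} for results in genus $2$ and $3$.

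Eriksson \cite[Theorem 4.1]{Eriksson} expressed the Deligne discriminant of a normal local complete intersection model in terms of the Artin conductor and local terms modeled on Laufer's formula for the Milnor number \cite{Laufer}. Proposition~\ref{Pformula} extends his formula to all normal models. Together with Theorem~\ref{Tlocal}, it writes the difference of the two sides of \eqref{Emain} as a sum of nonnegative terms. An interpretation of this difference was requested in \cite[\S1.2.1]{OS}.

\subsubsection{Surface singularities}
Over $\C$, upper bounds for $-K_V^2$ in terms of $p_g$ arise in work on Durfee's conjectures. Tomari \cite{Tomari} treated double points and Ashikaga \cite{Ashikaga} treated hypersurface triple points. Koll\'ar and N\'emethi \cite{KN} treated hypersurfaces and singularities with unimodular intersection form, and Enokizono \cite{Enokizono} considered complete intersections. Elliptic singularities of large multiplicity have been known to obstruct inequalities of this kind since Wahl's example \cite{Wahl81}. We do not use these results, but we borrow from \cite{KN} the idea of bounding $p_g$ from below by applying Riemann--Roch to a cycle close to a fraction of the canonical cycle.

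The counterexample of degree $n$ in Theorem~\ref{Tmain}(c) has embedding dimension $n$. This suggests a strengthening that we have not been able to prove.

\begin{question}
Does \eqref{Emain} hold for every normal Gorenstein model whose points have embedding dimension at most $12$?
\end{question}

\subsection{Summary of proof strategy}
In \S\ref{Sdisc} we deduce from \eqref{Esaito} that
\begin{equation}\label{Eformula}
\Delta(\mc{W})+\Art(X/K)=\epsilon+\sum_{w}\bigl(13\,p_g(R_w)-q(R_w)\bigr).
\end{equation}
The sum is over the singular points $w$ of $\mc{W}$, with completed local rings $R_w$. The integer $\epsilon\geq 0$ is the number of blowdowns from the minimal resolution of $\mc{W}$ to the minimal regular model. A Gorenstein point contributes $12p_g+K_V^2$. After this step the Swan conductor plays no further role.

In \S\ref{Slocal} we prove Theorem~\ref{Tlocal}. A wild cover has no usable explicit resolution, so we work on the base instead. We push canonical sheaves forward to a blowup of $\Spec S$, where the intersection form is diagonal. The resulting sheaves of rank $n$ have a subsheaf of rank one spanned by a general differential, and a quotient of rank one given by the trace. Riemann--Roch for the graded pieces bounds $p_g$ from below by a sum over the blown-up points, with one free integer parameter at each point. The quantity to be estimated is bounded above by a sum over the same points, and we compare the sums term by term. The unknown degree of the branch divisor is eliminated by treating two canonical sheaves at once: that of a large resolution and that of the minimal one.

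The following example proves Theorem~\ref{Tmain}(c).

\begin{example}\label{Esharp}
Let $\mc{E}$ be an elliptic curve over $\OO_K$, and let $\mc{L}$ be a line bundle of degree $n\geq 3$ on it. Choose sections $s_0,s_1,s_2$ of $\mc{L}$ such that $s_1$ has $n$ distinct zeros on $\mc{E}_k$, at none of which $s_0$ or $s_2$ vanishes. Define $\mc{X}\subseteq\mc{E}\times\P^1_{\OO_K}$ by
\[
\pi s_0v^2+s_1uv+s_2u^2=0.
\]
The special fiber is the union of $E=\mc{E}_k\times\{u=0\}$ and the graph of $-s_1/s_2$. These meet in $n$ points, where $\mc{X}$ has the form $xy=\pi$. So $\mc{X}$ is the minimal regular model of a smooth curve $X$ of genus $n+1$. It is semistable, $-\Art(X/K)=n$, and $\varphi=n-1$.

The projection to $\P^1_{\OO_K}$ has degree $n$ and contracts only $E$. Its Stein factorization $\mc{W}$ thus has one singular point, resolved by the elliptic curve $E$ with $(E,E)=-n$. We have $p_g=1$, because $H^1(E,\OO_E(-jE))=0$ for $j\geq 1$. The sheaf $\omega_{\mc{X}}(E)$ restricts to $\omega_E\cong\OO_E$, and a generator of $\omega_E$ lifts to a neighborhood of $E$ by \eqref{Evanishing} below. Hence the point is Gorenstein and $K_V=-E$. By \eqref{Eformula},
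\[
\Delta(\mc{W})=n+(12-n)=12.
\]
So \eqref{Emain} fails for $n\geq 13$. For $n\geq 14$, even the conductor exponent exceeds the discriminant. The case $n=12$ shows that the bound $11$ in Theorem~\ref{Tmain}(b) is also optimal.
\end{example}

\section*{Notation and conventions}
For lattices $\Lambda$ and $\Lambda'=\pi^m\Lambda$ in a one-dimensional $K$-vector space, we put $[\Lambda:\Lambda']=m$. From now on, $h^i$ is the length of a coherent cohomology group and $\chi=h^0-h^1$. If $\mc{F}'\subseteq\mc{F}$ are coherent sheaves on a model that agree on $X$, then $[\lambda(\mc{F}):\lambda(\mc{F}')]=\chi(\mc{F}/\mc{F}')$.

Let $R$ be as in Definition~\ref{Dq} and let $V'\to\Spec R$ be any resolution. A \emph{cycle} on $V'$ is a divisor supported on the exceptional curves. Intersection numbers are written $(\ ,\ )$, and line bundles are written additively inside them. A line bundle is \emph{nef} if it has nonnegative degree on every exceptional curve (on a model, on every vertical curve). The sheaf $\omega_V$ of the minimal resolution is nef. Coherent $H^2$ vanishes on $V'$, so $H^1$ is right exact. We use the following standard facts, valid in all characteristics (\cite[\S2]{Lip78}, \cite[Theorem 10.4]{Kollar}):
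\begin{gather}
H^1(V',\omega_{V'}\otimes\mc{L})=0\quad\text{for every nef line bundle }\mc{L},\label{Evanishing}\\
\length\bigl(\omega_R/H^0(V',\omega_{V'})\bigr)=h^1(V',\OO_{V'})=p_g(R).\label{Eduality}
\end{gather}
We set $\binom{b}{2}=b(b-1)/2$ for all $b\in\Z$.

\section{The discriminant and normal models}\label{Sdisc}

For any two Cohen--Macaulay models $\mc{W}$ and $\mc{X}$ of $X$, the definition gives
\begin{equation}\label{Ecompare}
\Delta(\mc{W})-\Delta(\mc{X})=13\,[\lambda(\omega_{\mc{W}}):\lambda(\omega_{\mc{X}})]-[\lambda(\omega_{\mc{W}}^{(2)}):\lambda(\omega_{\mc{X}}^{(2)})].
\end{equation}

\begin{prop}\label{Pformula}
Formula \eqref{Eformula} holds for every normal model $\mc{W}$.
\end{prop}

\begin{proof}
Let $\rho\colon\mc{X}\to\mc{W}$ be the minimal resolution. By \eqref{Evanishing}, we have $\lambda(\omega_{\mc{X}}^{\otimes m})=\lambda(\rho_*\omega_{\mc{X}}^{\otimes m})$ for $m=1,2$. So the first index in \eqref{Ecompare} is $\sum_w p_g(R_w)$, by \eqref{Eduality}. Both $\rho_*\omega_{\mc{X}}^{\otimes 2}$ and $\omega_{\mc{W}}^{(2)}$ have finite colength in the reflexive hull of $\omega_{\mc{W}}^{(2)}$, so the second index is $\sum_w q(R_w)$. Finally, $\Delta(\mc{X})=-\Art(X/K)+\epsilon$ by \eqref{Esaito} and \eqref{Eliu}.
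\end{proof}

\begin{lemma}\label{Lq}
If $R$ is Gorenstein, then $q(R)=p_g(R)-K_V^2$. If $R$ is rational, then $q(R)=0$.
\end{lemma}

\begin{proof}
In the Gorenstein case $\Omega=\omega_R^{(2)}\cong R$, and $Z=-K_V$ is effective because $K_V$ is nef. Adjunction gives $\chi(\OO_Z)=0$. By \eqref{Evanishing} and \eqref{Eduality},
\[
q(R)=\length\bigl(R/H^0(\OO_V(-2Z))\bigr)=p_g(R)+\chi(\OO_Z(-Z))=p_g(R)-K_V^2.
\]
In the rational case $\omega_R=H^0(\omega_V)$, and the nef bundle $\omega_V$ is globally generated \cite[Theorem 12.1]{Lip69}. As $k$ is infinite, two sections generate it. They give an exact sequence $0\to\OO_V\to\omega_V^{\oplus 2}\to\omega_V^{\otimes 2}\to 0$. Since $H^1(\OO_V)=0$, we get $H^0(\omega_V^{\otimes 2})=\omega_R^{(2)}$.
\end{proof}

We next compare $\Delta$ with the classical discriminants.

\begin{lemma}\label{Lclassical}
Let $\mc{W}$ be a model of one of the following kinds:
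\begin{enumerate}[\upshape (i)]
\item the double cover of $\P^1_{\OO_K}$ given by $y^2+h(x)y=f(x)$, with $\deg h\leq g+1$ and $\deg f\leq 2g+2$;
\item the intersection of $r-1$ hypersurfaces of degrees at least $2$ in $\P^r_{\OO_K}$.
\end{enumerate}
The equations of the given shape that do not define smooth curves are the zeros of an irreducible integer polynomial $D$ in the coefficients, and $\Delta(\mc{W})=\nu_K(D)$.
\end{lemma}

\begin{proof}
Let $\mathbb{A}$ be the affine space over $\Z$ of coefficients, and let $\Sigma\subseteq\mathbb{A}$ be the closed set of equations that do not define smooth curves. It is irreducible. In case (i) it is the zero set of the primitive irreducible polynomial $2^{-4(g+1)}\disc(h^2+4f)$, see \cite{Liu96}. In case (ii) it is the image of the set of pairs consisting of a point of $\P^r$ and equations vanishing there with dependent differentials. That set is irreducible, since the matrices of non-maximal rank form an irreducible scheme over $\Z$.

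Let $B\subseteq\mathbb{A}$ be the open set over which the fibers have dimension one. The universal curve over $B$ is flat and Gorenstein. So $\lambda(\omega)^{\otimes 13}\otimes\lambda(\omega^{\otimes 2})^{-1}$ is a line bundle on $B$ whose formation commutes with base change. The isomorphism $\mu$ trivializes it away from $\Sigma$, and $\Delta(\mc{W})$ is the order of $\mu$ along the $\OO_K$-point of $B$ defining $\mc{W}$.

There is a $\C[[t]]$-point of $B$ whose model is regular and whose special fiber has a single node. One can take $y^2=(x^2-t)(x^{2g}-1)$ in case (i), and a Lefschetz pencil near a singular member in case (ii). By \eqref{Esaito}, $\mu$ has order $1$ along this point. Hence $\Sigma$ has codimension one, say $\Sigma=\{D=0\}$, and the divisor of $\mu$ is $m\Sigma$ for an integer $m$ with $m\cdot\ord_t(D)=1$. Thus $m=1$.
\end{proof}

\begin{remark}\label{Rbundles}
Let $\psi\colon\mc{W}\to\P^1_{\OO_K}$ be a normal cover of degree $n\geq 3$. Then $\psi_*\omega_{\mc{W}}=(\psi_*\OO_{\mc{W}})^\vee(-2)$. Put $\mc{T}=(\psi_*\OO_{\mc{W}}/\OO)^\vee$. We claim that multiplication $(\Sym^2\mc{T})(-4)\to\psi_*\omega_{\mc{W}}^{(2)}$ is surjective. Take a local basis $1,x_1,\dots,x_{n-1}$ with dual basis $\eta_0,\dots,\eta_{n-1}$. For $i,j\geq 1$ we have $x_i\eta_j\equiv\delta_{ij}\eta_0$ modulo $\mc{T}$. For $i\neq j$, the identities $(x_j\eta_j)\eta_i=\eta_j(x_j\eta_i)$ and $(x_i\eta_i)(x_j\eta_j)=(x_i\eta_j)(x_j\eta_i)$ then put $\eta_0\eta_i$ and $\eta_0^2$ in the image, which proves the claim. The kernel is reflexive, hence a vector bundle. So the lattices defining $\Delta(\mc{W})$ are determinants of cohomology of bundles on $\P^1_{\OO_K}$ obtained from $\mc{T}$ and its quadratic relations. These are the bundles in which the equations of the cover are written in \cite{CE}.
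\end{remark}

\section{Proof of inequality \ref{Elocal}}\label{Slocal}

\subsection{Preliminary lemmas}
Let $V'$ be a resolution of $\Spec R$. For a torsion-free coherent sheaf $\mc{F}$ on $V'$, put
\[
e(\mc{F})=\length\bigl(H^0(U,\mc{F})/H^0(V',\mc{F})\bigr)+h^1(V',\mc{F})\ \geq\ 0.
\]
This is the modified Euler characteristic of Wahl \cite{Wahl93}. By \eqref{Evanishing} and \eqref{Eduality}, we have $e(\OO_{V'})=e(\omega_{V'})=p_g(R)$. We use the same notation on blowups of $\Spec S$. Lengths over $R$ and over $S$ agree, because the two rings have the same residue field. (We include this in the hypothesis of Theorem~\ref{Tlocal}; it holds in the applications above.)

\begin{lemma}\label{Le}
All sheaves below are torsion-free and coherent.
\begin{enumerate}[\upshape (i)]
\item The function $e$ is additive on short exact sequences that stay exact after applying $H^0(U,-)$.
\item If $\mc{F}'\subseteq\mc{F}$ agree on $U$, then $e(\mc{F}')-e(\mc{F})=\chi(\mc{F}/\mc{F}')$.
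\item If $\mc{F}$ is locally free of rank $r$ and $D$ is a cycle, then
\[
e(\mc{F})-e(\mc{F}(D))=(\det\mc{F},D)+\tfrac r2\,(D,D-\omega_{V'}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the long exact cohomology sequence and the snake lemma. For effective $D$, part (iii) follows from (ii) and Riemann--Roch for $\mc{F}(D)|_D$. In general write $D=D_1-D_2$ with $D_1,D_2$ effective, and compare both $\mc{F}$ and $\mc{F}(D)$ with $\mc{F}(D_1)$.
\end{proof}

Let $T\to\Spec S$ be a composition of blowups at closed points, and let $E_1,\dots,E_t$ be the total transforms on $T$ of the successive exceptional curves. They are effective and form a basis of the group of cycles. They satisfy
\[
(E_i,E_j)=-\delta_{ij},\qquad(\omega_T,E_j)=-1,\qquad\chi(\OO_{E_j})=1.
\]
If $\mc{F}$ is torsion-free on $T$, then $\mc{F}^{\vee\vee}$ is locally free, and we put $d_j(\mc{F})=(\det\mc{F}^{\vee\vee},E_j)$. These degrees are additive in exact sequences. They depend only on the restriction of $\mc{F}$ to the complement of finitely many closed points. The next lemma is a relative of the Hoskin--Deligne formula for the colength of a complete ideal; compare \cite{KM}.

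\begin{lemma}\label{Llower}
If $\mc{F}$ is torsion-free of rank $r$ on $T$, then for all integers $b_1,\dots,b_t$,
\[
e(\mc{F})\geq\sum_j\Bigl(b_j\,d_j(\mc{F})-r\binom{b_j}{2}\Bigr).
\]
In particular, $e(\mc{F})\geq\sum_j\binom{d_j(\mc{F})+1}{2}$ when $r=1$.
\end{lemma}

\begin{proof}
The quotient $\mc{F}^{\vee\vee}/\mc{F}$ has finite length, so $e(\mc{F})\geq e(\mc{F}^{\vee\vee})$ by Lemma~\ref{Le}(ii). Apply Lemma~\ref{Le}(iii) to $\mc{F}^{\vee\vee}$ and $D=\sum b_jE_j$, and use $e(\mc{F}^{\vee\vee}(D))\geq 0$. For the last assertion take $b_j=d_j(\mc{F})$.
\end{proof}

The last lemma tells us how to choose the $b_j$.

\begin{lemma}\label{Lnumerical}
Let $M$ and $N\geq 5$ be integers with $(N-4)(M-5)\geq 8$. Let $a_0,a_1$ and $z\geq 0$ be integers, and put $s=a_0+a_1$ and $l=\binom{a_0+1}{2}+\binom{a_1+1}{2}$. Then there is an integer $b\geq 0$, equal to $0$ if $z=0$, such that
\[
sz\leq Nl+Mb\,\bigl(z-s-(N-2)b\bigr).
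\]
\end{lemma}

\begin{proof}
If $sz\leq Nl$, take $b=0$. Since $l\geq 0$, this covers the cases $z=0$ and $s\leq 0$. Otherwise $s\geq 1$ and $z>z_*$, where $z_*=Nl/s$. Take $b=\lceil s/M\rceil$. As $Mb\geq s$, the right side minus the left side is a nondecreasing function of $z$. At $z_*$ it equals $Mb(z_*-s-(N-2)b)$. So it suffices to show that
\[
z_*-s\geq(N-2)b.
\]
If $s=1$, this holds because $l\geq 1$ and $b=1$. Let $s\geq 2$. Convexity gives $l\geq s(s+2)/4$, and so
\[
4(z_*-s)\geq(N-4)s+2N.
\]
The right side is at least $4(N-2)$, which settles the case $b=1$. If $b\geq 2$, then $s\geq(b-1)M+1$. The hypothesis says that $(N-4)M\geq 5N-12$. Therefore
\[
(N-4)s+2N\geq(b-1)(5N-12)+3N-4=4(N-2)b+(b-2)(N-4)\geq 4(N-2)b.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems~\ref{Tlocal} and \ref{Tmain}}
Let $S\subseteq R$ be as in Theorem~\ref{Tlocal}. Write $p=p_g(R)$ and $q=q(R)$, and let $F$ be the fraction field of $S$. If $R$ is regular there is nothing to prove, so assume that it is singular. Then $n\geq 2$.

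Each exceptional curve of $V$ defines a valuation of $F$ whose residue field is transcendental over $k$. By Zariski's lemma \cite[Theorem 8.3.26]{LiuBook}, we can choose $T\to\Spec S$ as above so that each of these valuations is centered on a curve of $T$. Choose a resolution $\tV$ of $\Spec R$ with morphisms
\[
\sigma\colon\tV\to V,\qquad\psi\colon\tV\to T.
\]
By the choice of $T$,
\begin{equation}\label{Econtract}
\text{every curve contracted by $\psi$ is contracted by $\sigma$.}
\end{equation}
Put $\kappa=\sigma^*\omega_V$. It is nef, and $\omega_{\tV}=\kappa(P)$ for an effective cycle $P$ contracted by $\sigma$.

Since $R$ is Cohen--Macaulay, it is a free $S$-module with a basis $1,x_1,\dots,x_{n-1}$. We identify $\omega_S$ with $S$ and $\omega_R$ with $\Hom_S(R,S)$. The trace map $\tau\colon\omega_R\to S$ is then evaluation at $1$. Its kernel is a direct summand of rank $n-1$. The kernel generates $\omega_R$ as an $R$-module, since it contains the dual basis vector $\eta_1$ and $\tau(x_1\eta_1)=1$.

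Let $C$ be an exceptional curve of $\tV$. The elements of $\ker\tau$ whose order along $C$ is not minimal among the elements of $\omega_R$ therefore form a proper $S$-submodule. This submodule contains $\mathfrak{m}_S\ker\tau$. As $k$ is infinite, we can choose $\eta\in\ker\tau$ of minimal order along every exceptional curve of $\tV$. Then $S\eta\subseteq\ker\tau\subseteq\omega_R$ are direct summands.

Write the divisor of $\eta$, as a rational section of $\omega_{\tV}$, in the form $\Gamma-Z_0$. Here $Z_0$ is a cycle and $\Gamma$ is effective with no exceptional component. Put $Z_1=Z_0+P$ and
\[
H=\omega_{\tV}(Z_0)=\kappa(Z_1)\cong\OO_{\tV}(\Gamma).
\]
Then $H$ is nef, and $H^0(\tV,H)=\omega_R$ by the choice of $\eta$.

Now consider the torsion-free sheaves $\mc{M}_0=\psi_*\omega_{\tV}$ and $\mc{M}_1=\psi_*\kappa$ of rank $n$ on $T$. Both $\omega_{\tV}$ and $\kappa$ have the same cohomology as $\omega_V$. By the Leray spectral sequence, $H^1(T,\mc{M}_i)=0$ and $e(\mc{M}_i)=p$. Intersect $\mc{M}_i$ with the flag $F\eta\subseteq F\otimes\ker\tau\subseteq F\otimes\omega_R$. Call the graded pieces of the resulting filtration $\mc{A}_i$, $\mc{G}_i$ and $\mc{Q}_i$. They are torsion-free of ranks $1$, $n-2$ and $1$. Lemma~\ref{Le}(i) gives
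\begin{equation}\label{Eadd}
p=e(\mc{A}_i)+e(\mc{G}_i)+e(\mc{Q}_i)\qquad(i=0,1).
\end{equation}
Since $\eta$ belongs to an $S$-basis of $\omega_R$, a multiple $a\eta$ with $a\in F$ is regular over an open subset of the punctured spectrum of $S$ exactly when $a$ is. Comparing orders along exceptional curves, we obtain
\begin{equation}\label{EA}
\mc{A}_i=\bigl(F\cap\psi_*\OO_{\tV}(-Z_i)\bigr)\,\eta.
\end{equation}
We set $\alpha=e(\mc{A}_0)+e(\mc{A}_1)$.

\begin{prop}\label{Pq}
We have $q\leq(\kappa,Z_1)+4p-\frac32\alpha$.
\end{prop}

\begin{proof}
Put $e_i=e(\OO_{\tV}(-Z_i))$. The Leray spectral sequence gives $e_i\geq e(\psi_*\OO_{\tV}(-Z_i))$. As $S$ is a direct summand of $R$, Lemma~\ref{Le}(i) and \eqref{EA} then give $e_i\geq e(\mc{A}_i)$.

Since $(\kappa,P)=0$, we have $(Z_1,P)=(H,P)$. Lemma~\ref{Le}(iii) applied to $\OO_{\tV}$ yields
\[
2(p-e_0)=(Z_0,H),\qquad 2(p-e_1)=(Z_1,H+P)=(Z_0,H)+2(H,P).
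\]
Hence $e_0-e_1=(H,P)\geq 0$. Applied to $\omega_{\tV}$, the same lemma yields $e(H)=e_0$. This means that $h^1(H)=e_0$, because $H^0(\tV,H)=\omega_R$. The cokernel of $\eta\colon H\to H^{\otimes 2}$ is supported on the affine scheme $\Gamma$, so $h^1(H^{\otimes 2})\leq e_0$.

We have $\omega_R^{(2)}\subseteq H^0(H^{\otimes 2})$ and $H^0(\omega_V^{\otimes 2})=H^0(\kappa^{\otimes 2})$. Definition~\ref{Dq} therefore gives
\[
q\leq e(\kappa^{\otimes 2})-e(H^{\otimes 2})+h^1(H^{\otimes 2}).
\]
By Lemma~\ref{Le}(iii) with $D=2Z_1$,
\begin{align*}
e(\kappa^{\otimes 2})-e(H^{\otimes 2})&=(Z_1,\kappa+2H-P)=(\kappa,Z_1)+2(Z_0,H)+(H,P)\\
&=(\kappa,Z_1)+4(p-e_0)+(e_0-e_1).
\end{align*}
So $q\leq(\kappa,Z_1)+4p-2e_0-e_1$. Since $e_0\geq e_1$, we have $2e_0+e_1\geq\frac32(e_0+e_1)\geq\frac32\alpha$.
\end{proof}

To estimate $(\kappa,Z_1)$, define
\[
a_{ij}=d_j(\mc{A}_i),\qquad s_j=a_{0j}+a_{1j},\qquad z_j=(\kappa,\psi^*E_j),\qquad c_j=d_j(\mc{Q}_1)+1.
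\]
Each $z_j$ is nonnegative because $\kappa$ is nef.

\begin{lemma}\label{Ldegrees}
The following hold.
\begin{enumerate}[\upshape (i)]
\item $2(\kappa,Z_1)\leq\sum_j s_jz_j$.
\item $d_j(\mc{G}_0\oplus\mc{G}_1)=z_j-s_j-c_j-(n-2)$ for all $j$.
\item $c_jz_j=0$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\mc{A}_i^{\vee\vee}=\OO_T(-A_i)\eta$ with $A_i=\sum_j a_{ij}E_j$. Let $C$ be an exceptional curve of $\tV$ that $\sigma$ does not contract. By \eqref{Econtract}, it dominates a curve of $T$. So by \eqref{EA}, the coefficient of $C$ in $\psi^*A_i$ is at least its coefficient in $Z_i$, which is also its coefficient in $Z_1$. The bundle $\kappa$ has nonnegative degree on these curves and degree zero on all the others. Hence $(\kappa,Z_1)\leq(\kappa,\psi^*A_i)=\sum_j a_{ij}z_j$. Add the cases $i=0$ and $i=1$.

(ii) Away from finitely many closed points of $T$, the map $\psi$ is finite and flat. There we have
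\[
\mc{M}_0=\mc{H}om(\psi_*\OO_{\tV},\omega_T),\qquad\det\mc{M}_1=\det(\psi_*\OO_{\tV})\otimes\Nm_\psi(\kappa),
\]
and so $\det\mc{M}_0\otimes\det\mc{M}_1=\omega_T^{\otimes n}\otimes\Nm_\psi(\kappa)$. The projection formula gives $d_j(\mc{M}_0)+d_j(\mc{M}_1)=z_j-n$. On the same open set, $\OO_T$ is locally a direct summand of $\psi_*\OO_{\tV}$, so $\tau$ identifies $\mc{Q}_0$ with $\omega_T$. Thus $d_j(\mc{Q}_0)=-1$, and (ii) follows from the additivity of $d_j$.

(iii) Since $H^1(T,\mc{M}_1)=0$, the first cohomology groups of $\mc{Q}_1$, of $\mc{Q}_1^{\vee\vee}$, and of $\mc{Q}_1^{\vee\vee}|_{E_j}$ vanish in turn. The last sheaf has Euler characteristic $c_j$, so $c_j\geq 0$. It remains to show that $\sum_j c_jz_j=0$.

Because $\mc{M}_1\subseteq\mc{M}_0$, the map $\tau$ identifies $\mc{Q}_1^{\vee\vee}$ with $\omega_T(-B)$ for an effective cycle $B$. Comparing degrees shows that $B=\sum_j c_jE_j$. Let $\xi$ be the generic point of a component of $B$, and let $u$ be a uniformizer at $\xi$. For $\phi\in\mc{M}_{1,\xi}$ and $x\in(\psi_*\OO_{\tV})_\xi$, we have $\phi(x)=\tau(x\phi)\in u\,\omega_{T,\xi}$. Hence $\mc{M}_{1,\xi}\subseteq u\mc{M}_{0,\xi}$. So $\kappa\neq\omega_{\tV}$ along every curve of $\tV$ above $\xi$, and all these curves lie in the support of $P$. Together with \eqref{Econtract}, this shows that $\sigma$ contracts every component of $\psi^*B$. Therefore $\sum_j c_jz_j=(\kappa,\psi^*B)=0$.
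\end{proof}

\begin{prop}\label{Pkey}
Let $M$ and $N$ be as in Lemma~\ref{Lnumerical}, with $N\geq n$. Then
\[
2(\kappa,Z_1)\leq N\alpha+M(2p-\alpha).
\]
\end{prop}

\begin{proof}
For each $j$, apply Lemma~\ref{Lnumerical} to $(a_{0j},a_{1j},z_j)$, and call the resulting integers $l_j$ and $b_j$. The rank one case of Lemma~\ref{Llower} gives $\alpha\geq\sum_j l_j$. If $b_j\neq 0$ then $z_j\neq 0$, so $b_jc_j=0$ by Lemma~\ref{Ldegrees}(iii). Apply Lemma~\ref{Llower} to $\mc{G}_0\oplus\mc{G}_1$, which has rank $2(n-2)$. With \eqref{Eadd} and Lemma~\ref{Ldegrees}(ii), we get
\[
2p-\alpha\geq e(\mc{G}_0\oplus\mc{G}_1)\geq\sum_j b_j\bigl(z_j-s_j-(n-2)b_j\bigr)\geq\sum_j b_j\bigl(z_j-s_j-(N-2)b_j\bigr).
\]
Summing the inequalities of Lemma~\ref{Lnumerical} now gives $\sum_j s_jz_j\leq N\alpha+M(2p-\alpha)$. Lemma~\ref{Ldegrees}(i) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tlocal}]
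Take $N=\max(n,10)$ and $M=N-3$, so that $(N-4)(M-5)\geq 12$. Proposition~\ref{Pkey} reads $(\kappa,Z_1)\leq(N-3)p+\frac32\alpha$. Proposition~\ref{Pq} then gives $q\leq(N+1)p$.

Suppose that $R$ is Gorenstein. Then $\eta$ generates $\omega_R$, since non-units of $R$ vanish along every exceptional curve. So $\Gamma=0$ and $Z_1=-\sigma^*K_V$, which gives $(\kappa,Z_1)=-K_V^2$. Proposition~\ref{Pkey} with $M=N=\max(n,8)$ gives $-K_V^2\leq Np$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Each $R_w$ is finite of degree at most $n$ over a completed local ring of $\mc{Y}$, and both rings have residue field $k$. Proposition~\ref{Pformula} and Theorem~\ref{Tlocal} give, for every $n$,
\[
\Delta(\mc{W})+\Art(X/K)\geq\epsilon+\bigl(12-\max(n,10)\bigr)\sum_w p_g(R_w).
\]
This proves (a). If $n\leq 11$ and the left side is zero, then $\epsilon=0$ and every $p_g(R_w)$ is zero. The converse follows from \eqref{Eformula} and Lemma~\ref{Lq}. This proves (b). Part (c) is Example~\ref{Esharp}.
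\end{proof}

\subsection{Proof of Proposition~\ref{Pcanonical}}
Let $\mc{X}_0$ be the minimal regular model, and let $\mc{X}$ be a regular model dominating both $\mc{X}_0$ and $\mc{W}$. In this subsection, $\kappa$ and $H$ denote the pullbacks of $\omega_{\mc{X}_0}$ and $\omega_{\mc{W}}$ to $\mc{X}$. Both are nef, and $H=\kappa(Z)$ for a vertical divisor $Z$. Put $p=[\lambda(\omega_{\mc{W}}):\lambda(\omega_{\mc{X}_0})]$.

\begin{lemma}\label{Lnonnormal}
We have $\Delta(\mc{W})+\Art(X/K)=12p-(Z,H+\kappa)$.
\end{lemma}

\begin{proof}
For a line bundle $\mc{L}$ on a model, put $\langle\mc{L}\rangle=\lambda(\mc{L}^{\otimes 2})\otimes\lambda(\mc{L})^{\otimes -2}\otimes\lambda(\OO)$. This lattice is unchanged by pullback along a morphism $\rho$ of models. Indeed, the cone of $\OO\to R\rho_*\OO$ is supported on the special fiber, so the Euler characteristic of its twist by $\mc{L}^{\otimes m}$ is an affine function of $m$.

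Riemann--Roch on $\mc{X}$ gives $[\lambda(H^{\otimes m}):\lambda(\kappa^{\otimes m})]=\frac m2(Z,mH+m\kappa-\omega_{\mc{X}})$. Taking the second difference in $m$, we find that $[\langle\omega_{\mc{W}}\rangle:\langle\omega_{\mc{X}_0}\rangle]=(Z,H+\kappa)$. Duality identifies $\lambda(\OO)$ with $\lambda(\omega)$ on both $\mc{W}$ and $\mc{X}_0$, compatibly on $X$. So $[\lambda(\OO_{\mc{W}}):\lambda(\OO_{\mc{X}_0})]=p$. It follows that
\[
[\lambda(\omega_{\mc{W}}^{\otimes 2}):\lambda(\omega_{\mc{X}_0}^{\otimes 2})]=p+(Z,H+\kappa).
\]
Now use \eqref{Ecompare} and \eqref{Esaito}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pcanonical}]
The trace map gives an inclusion $H^0(\kappa)=H^0(\omega_{\mc{X}})\subseteq H^0(\omega_{\mc{W}})$. The hypothesis $H^0(\mc{W}_k,\OO)=k$ implies that the trace $H^1(\omega_{\mc{W}})\to\OO_K$ is an isomorphism. Hence $H^1(\omega_{\mc{X}})\to H^1(\omega_{\mc{W}})$ is surjective, and
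\[
p\geq\length\bigl(H^0(\omega_{\mc{W}})/H^0(\kappa)\bigr).
\]
As $k$ is infinite, two sections $\eta_0,\eta_1$ generate $\omega_{\mc{W}}$. After changing the basis of their span, there are integers $0\leq a_0\leq a_1$ with $a_0+a_1\leq p$ and $\pi^{a_i}\eta_i\in H^0(\kappa)$.

Then $\pi^{a_1}H\subseteq\kappa$, so $Z\leq a_1\mc{X}_k$ and $(Z,\kappa)\leq(2g-2)a_1$. Next let $C$ be a vertical curve with $(H,C)>0$. The section $\eta_0$ of $H$ does not vanish identically on $C$, for otherwise $\eta_1$ would trivialize $H|_C$. So $Z\leq a_0\mc{X}_k$ along every such $C$, and $(Z,H)\leq(2g-2)a_0$. Lemma~\ref{Lnonnormal} now gives
\[
\Delta(\mc{W})+\Art(X/K)\geq(14-2g)\,p\geq 0.\qedhere
\]
\end{proof}

\begin{remark}
In large degree, \eqref{Emain} cannot be repaired by multiplying $\Delta$ by a positive constant depending on the degree. By Winters's existence theorem \cite{Winters}, there is a regular model over $\C[[t]]$ with special fiber $E_1+\dots+E_4+2(C_1+\dots+C_r)$ of the following shape. The $E_i$ are disjoint elliptic curves, the $C_j$ are disjoint smooth rational curves, and each $E_i$ meets each $C_j$ once, transversally. This model is minimal, with $(E_i,E_i)=-2r$ and $2g-2=8r$. Its special fiber has Euler characteristic $-2r$, so $-\Art(X/K)=6r$. Contract the four curves $E_i$. As in Example~\ref{Esharp}, the resulting normal Gorenstein model has
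\[
\Delta(\mc{W})=6r+4(12-2r)=48-2r.
\]
Like every normal model, it is finite over $\P^1_{\OO_K}$. Its discriminant is zero for $r=24$ and negative for $r>24$.
\end{remark}

\end{document}
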